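\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\bT}{\mathbf T}
\newcommand{\bI}{\mathbf I}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\operatorname{\bf E}}
\renewcommand{\Pr}{\operatorname{\bf Pr}}

\title{Extending every matching to a Hamilton cycle\\ in random and pseudorandom graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Espig, Frieze and Krivelevich showed that if a perfect matching $M$ of $K_n$ is fixed in advance, then w.h.p.\ the random graph process extends $M$ to a Hamilton cycle as soon as it has no isolated vertex. We let $M$ be any matching, chosen after the process has been seen. We show that w.h.p., at every time and for every $M$, an extension exists unless the vertices of degree at most two forbid it in an obvious way. In particular, all perfect matchings of $K_n$ extend at the moment the graph becomes Hamiltonian. The proof rests on a deterministic theorem: pseudorandom digraphs are Hamiltonian, even when their degrees are bounded. This also shows that every matching of $K_n$ extends in every $(n,d,\lambda)$-graph for which $d/\lambda$ exceeds an absolute constant.
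\end{abstract}

\section{Introduction}
This paper is about Hamilton cycles that are required to contain a given set of edges. Let $G$ be a graph and let $F$ be a matching, or more generally a linear forest, on the same vertex set. The edges of $F$ need not belong to $G$. We say that $F$ \emph{extends} in $G$ if $G\cup F$ has a Hamilton cycle containing $F$.

Let $G_0,G_1,\ldots,G_{\binom n2}$ be the random graph process on $[n]$ and let
\[
\tau_j=\min\set{m:\delta(G_m)\ge j}.
\]
Bollob\'as \cite{B} and Ajtai, Koml\'os and Szemer\'edi \cite{AKS} proved that with high probability (w.h.p.) the process becomes Hamiltonian at time $\tau_2$. In our language, this is when the empty matching first extends. Espig, Frieze and Krivelevich \cite{EFK} proved that a perfect matching fixed in advance w.h.p.\ first extends at time $\tau_1$. From this they obtained the hitting time for a \emph{zebraic} Hamilton cycle, one whose edges alternate in color under a random black-white coloring. Anastos and Frieze \cite{AF} extended the latter result to all patterns of bounded period. Arbitrary patterns were studied by Frieze and Pegden \cite{FPe} and by Christoph, Martinsson and Milojevi\'c \cite{CMM}. Recently Glock, Lichev and Sgueglia \cite{GLS} showed that for fixed $j$, w.h.p.\ $G_{\tau_j}$ has $j$ perfect matchings, any two of which form a Hamilton cycle.

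We ask what happens when the matching is chosen by an adversary who knows the graph. A graph in which every perfect matching of $K_n$ extends is called \emph{pairing-Hamiltonian} \cite{AAAHST}. Fink \cite{Fi} proved Kreweras' conjecture by showing that hypercubes have this property. For random graphs a union bound is of no help. The number of perfect matchings is $e^{(1/2+o(1))n\log n}$, while at the relevant density $G_{n,p}$ has no edges at all with probability $e^{-(1/2+o(1))n\log n}$.

There are two obvious obstructions. Given a matching $M$, define the \emph{demand} $b(v)$ of a vertex to be 1 if $M$ covers $v$ and 2 otherwise. Call $v$ \emph{tight} if $d_G(v)=b(v)$, and call an edge of $G$ \emph{forced} if it meets a tight vertex. We say that $M$ is \emph{admissible} for $G$ if
\begin{description}
\item[(i)] $d_G(v)\ge b(v)$ for every vertex $v$, and
\item[(ii)] $M$ and the forced edges together contain no cycle, where a forced edge that lies in $M$ counts as a cycle of length two.
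\end{description}
Our main result is that there is no other obstruction, at any time.

\begin{theorem}\label{th1}
W.h.p.\ the following holds for every $m$ and every matching $M$ of $K_n$ simultaneously: $M$ extends in $G_m$ if and only if $M$ is admissible for $G_m$.
\end{theorem}

An \emph{end} of a linear forest is a vertex of degree at most one in it.

\begin{corollary}\label{cor1}
Each of the following holds w.h.p.
\begin{description}
\item[(a)] For even $n$, the process first becomes pairing-Hamiltonian at time $\tau_2$.
\item[(b)] The first time at which every matching of $K_n$ extends is $\tau_3$.
\item[(c)] Let $F$ be a spanning linear forest of $K_n$, fixed in advance, whose number of components tends to infinity. Then $F$ extends in $G_m$ if and only if every end $v$ of $F$ has at least $2-d_F(v)$ neighbors in $G_m$ among the ends of $F$.
\end{description}
\end{corollary}

When $F$ is a perfect matching, (c) is the main theorem of \cite{EFK}. When $F$ has no edges it is the theorem of \cite{AKS,B}.

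Now color each edge of the process black or white, uniformly and independently. Let $\tau_{1,1}$ be the first time at which every vertex meets both colors. For even $n$ there is w.h.p.\ a black perfect matching at this time \cite{BT}, so the next statement strengthens the zebraic result of \cite{EFK}.

\begin{corollary}\label{cor2}
Let $n$ be even. W.h.p., for all $m\ge\tau_{1,1}$, every black perfect matching of $G_m$ lies in a zebraic Hamilton cycle of $G_m$.
\end{corollary}

\subsection{Directed and pseudorandom versions}
Orienting and contracting the edges of $M$ turns our problem into one about directed Hamilton cycles. Since $M$ is adversarial, we want a deterministic condition for these. Our digraphs have no loops or parallel arcs, but may have opposite arcs. For vertex sets $S,T$, which may overlap, $e(S,T)$ is the number of arcs from $S$ to $T$. A graph is regarded as a digraph by replacing each edge with two opposite arcs. For $d>0$, call a digraph on $n$ vertices \emph{$(d,K,\e)$-uniform} if all its in-degrees and out-degrees lie in $[d/K,Kd]$ and
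\begin{equation}\label{disc}
\left|e(S,T)-\frac{d|S||T|}{n}\right|\le\e d(|S|+|T|)\qquad\text{for all }S,T.
\end{equation}

\begin{theorem}\label{th2}
For every $K\ge1$ there is $\e>0$ such that every $(d,K,\e)$-uniform digraph has a directed Hamilton cycle.
\end{theorem}

\begin{theorem}\label{th3}
For every $K\ge1$ there is $\e>0$ with the following property. Let $d>0$ and let $G$ be a graph of maximum degree at most $Kd$ that satisfies \eqref{disc}. Let $F$ be a linear forest on $V(G)$ and let $U$ be its set of ends. If $\delta(G[U])\ge d/K$ then $F$ extends in $G$.
\end{theorem}

The degree $d$ may be a constant in both theorems. By the expander mixing lemma, a $d$-regular digraph whose adjacency matrix has second singular value $\lambda\le\e d$ is $(d,1,\e)$-uniform. So there is an absolute constant $C$ such that every such digraph with $d/\lambda\ge C$ is Hamiltonian, and every matching of $K_n$ extends in every $(n,d,\lambda)$-graph with $d/\lambda\ge C$. By Friedman's bound $\lambda\le2\sqrt{d-1}+o(1)$ \cite{Fr}, the latter applies w.h.p.\ to the random $d$-regular graph for every large fixed $d$.

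That these $(n,d,\lambda)$-graphs are Hamiltonian was conjectured by Krivelevich and Sudakov \cite{KS} and proved by Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS}. We do not use their result, so we obtain a new proof of the conjecture. Their theorem needs only vertex expansion, and we do not prove Theorem \ref{th2} in that generality.

For digraphs, the closest earlier result is a criterion of Montgomery \cite[Theorem 2.2]{Mo}, which improved one of Ferber, Nenadov, Noever, Peter and \v Skori\'c \cite{FNNPS}. It is suited to resilience questions, which ours is not, but it needs degrees $\Omega(\log n)$. A Hamiltonicity lemma for expanding digraphs, adapted from M\"uyesser \cite{Mu} and also applied after contracting paths, appears in \cite[Section 11]{LA}. The tools that we borrow are credited in Section \ref{outline2}.

Theorems \ref{th1}, \ref{th2} and \ref{th3} are proved in Sections \ref{th1proof}, \ref{th2proof} and \ref{th3proof}. Theorem \ref{th1} is deduced from Theorem \ref{th3}, which in turn is deduced from Theorem \ref{th2}.

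\section{Notation}\label{notation}
Logarithms are natural unless a base is shown. The \emph{underlying multigraph} of a digraph has one edge for each arc, so that opposite arcs give a cycle of length two. The \emph{girth} of a digraph is that of its underlying multigraph.

If a digraph with at least one arc satisfies \eqref{disc}, then
\begin{equation}\label{large}
n\ge\frac1{2\e}\qquad\text{and}\qquad d\ge\frac1{4\e}.
\end{equation}
Indeed, $S=T=\set v$ gives $d/n\le2\e d$, and the two ends of an arc give $1\le d/n+2\e d$.

For reference, here are the parameters of Section \ref{th1proof}:
\[
p_0=\frac{\log n-\log\log n}{n},\qquad p_1=\frac{\log n+3\log\log n}{n}.
\]
The following are used from Section \ref{tools} to the end of Section \ref{th2proof}, where $d$ is a large constant:
\begin{align*}
&\alpha=\frac1{5K},\qquad \gamma=\frac{\alpha}{100},\qquad \eta=d^{-1/4},\qquad \mu=\lceil3\eta n\rceil,\qquad g=\frac{\log n}{10\log d},\\
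&k=2\lceil\log_2n\rceil,\qquad J=\lceil3\log\log n\rceil,\qquad h=\lceil\sqrt{\log n}\,\rceil,\qquad L=k^8.
\end{align*}

\section{Probabilistic Inequalities}
The following tools are standard, see \cite{AS,FK}.

\medskip\noindent{\bf Chernoff Bounds:} Let $\xi$ be a sum of independent random variables with values in $[0,1]$. Then
\begin{align}
\Pr(|\xi-\E\xi|\ge t)&\le2e^{-t^2/(3\nu)}&&\text{if }\E\xi\le\nu\text{ and }0\le t\le\nu,\label{ch1}\\
\Pr(\xi\ge t)&\le(e\nu/t)^t&&\text{if }\E\xi\le\nu\le t,\label{ch2}\\
\Pr(\xi\le t)&\le e^{-\nu}(e\nu/t)^t&&\text{if }\E\xi=\nu\ge t>0.\label{ch3}
\end{align}

\noindent{\bf Local Lemma:} Consider finitely many bad events, each determined by a specified set of variables from an independent family. Write $\cB\sim\cA$ if $\cB=\cA$ or the two events share a variable. Suppose that there are numbers $s(\cA)$ for which the \emph{weights} $w(\cA)=e^{s(\cA)}\Pr(\cA)$ satisfy
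\begin{equation}\label{lll1}
w(\cA)\le\frac12\quad\text{and}\quad\sum_{\cB\sim\cA}w(\cB)\le\frac{s(\cA)}2\qquad\text{for every }\cA.
\end{equation}
Then with positive probability no bad event occurs. This follows from the general Local Lemma, since $1-x\ge e^{-2x}$ on $[0,1/2]$. Taking $s\equiv1$, we see that it is enough to have
\begin{equation}\label{lll2}
\sum_{\cB\sim\cA}\Pr(\cB)\le\frac16\qquad\text{for every }\cA.
\end{equation}

\section{Proof of Theorem \ref{th1}}\label{th1proof}
\subsection{Outline of proof}
We first record some properties of the process that do not involve $M$. Given an admissible $M$, we then add edges to it so that every vertex of low degree lies in the interior of a path. Theorem \ref{th3} extends the resulting linear forest. Vertices of low degree are disposed of in a similar way in \cite{Mo}.

\subsection{Structural properties}
Generate the process by giving the edges of $K_n$ independent uniform labels from $[0,1]$ and inserting them in increasing order. For $i=0,1$ let $\G_i$ consist of the edges with label at most $p_i$. Call a vertex \emph{small} if its degree in $\G_0$ is less than $\log n/100$. Let $V_*$ consist of the vertices of degree at most two in $\G_0$, together with their neighbors in $\G_1$. Let $\e\in(0,1)$ be given by Theorem \ref{th3} for $K=200$, and put $d=\log n$.

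\begin{lemma}\label{struct}
The following hold w.h.p.
\begin{description}
\item[(a)] $\G_0$ has an isolated vertex, and all degrees in $\G_1$ lie in $[3,10\log n]$.
\item[(b)] $|V_*|\le\log^6n$.
\item[(c)] No two small vertices are within distance four in $\G_1$.
\item[(d)] Every graph $G$ with $\G_0\subseteq G\subseteq\G_1$ satisfies \eqref{disc}.
\end{description}
\end{lemma}
\begin{proof}
(a) The statements about minimum degree are classical, see \cite{FK}. The upper bound follows from \eqref{ch2}.

(b) The expected number of vertices of degree at most two in $\G_0$ is $O(\log^3n)$. Apply Markov's inequality and (a).

(c) By \eqref{ch3}, a binomial variable with parameters $n-5$ and $p_0$ is at most $\log n/100$ with probability at most $n^{-0.9}$. Considering only the edges from the ends of a path to vertices off the path, we see that the expected number of offending paths is at most $\sum_{j=1}^4n^{j+1}p_1^jn^{-1.8}=o(1)$.

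(d) By monotonicity it suffices to treat $\G_0$ and $\G_1$. Let $u=\max\set{|S|,|T|}\ge1$. In either graph $e(S,T)/2$ is a sum of independent variables with values in $[0,1]$. The mean of $e(S,T)$ is $d|S||T|/n+o(du)$ and is at most $2du^2/n$. Put $\theta=\e^2/100$.

If $u\ge\theta n$ then \eqref{ch1} bounds the failure probability by $e^{-\Omega(dn)}$, and there are at most $4^n$ pairs. If $u<\theta n$ then $d|S||T|/n\le\e du$, so \eqref{disc} can fail only if $e(S,T)\ge\e du$. By \eqref{ch2} this has probability at most
\[
\left(\frac{2eu}{\e n}\right)^{\e du/2}\le\left(\frac{u}{en}\right)^{\e du/4}.
\]
There are at most $(en/u)^{2u}$ pairs with a given $u$, and so the total is $o(1)$.
\end{proof}

\subsection{Covering the small vertices}
\begin{lemma}\label{window}
Suppose that the properties in Lemma \ref{struct} hold and that $\G_0\subseteq G\subseteq\G_1$. Then a matching $M$ extends in $G$ if and only if it is admissible for $G$.
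\end{lemma}
\begin{proof}
Let $H$ be a Hamilton cycle that extends $M$. Each vertex $v$ meets $b(v)$ edges of $H\setminus M$, and these lie in $G$. This gives (i), and shows that all forced edges lie in $H\setminus M$. There are at most $2|V_*|<n/2$ forced edges, so together with $M$ they form a proper subgraph of $H$. This gives (ii).

Now let $M$ be admissible. Tight vertices are small, and by Lemma \ref{struct}(c) the closed neighborhoods of small vertices are disjoint. So $M$ and the forced edges form a linear forest in which all tight vertices have degree two.

Take the other small vertices $v$ in turn, and add $b(v)$ edges of $G$ at $v$, one at a time. Whenever an edge is to be added, $v$ is an end of the current forest. Since $d_G(v)>b(v)$, it has at least two neighbors that have not yet been chosen. These neighbors meet no forced or added edge, so they are ends too. At most one of them lies on the path containing $v$. We join $v$ to one that does not, and we still have a linear forest.

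Let $F\supseteq M$ be the final forest and let $U$ be its set of ends. No vertex of $U$ is small. Each vertex outside $U$ is either small or one of the at most two vertices joined to a small vertex by an edge of $F\setminus M$. Any vertex has at most one small vertex within distance two, and hence at most three neighbors outside $U$. Thus $\delta(G[U])\ge\log n/100-3\ge d/200$. By Lemma \ref{struct}(a),(d) and Theorem \ref{th3}, $F$ extends in $G$. As $F\setminus M\subseteq G$, so does $M$.
\end{proof}

If $G_m\subseteq\G_0$ then $G_m$ has an isolated vertex, and no matching is admissible or extends. If $G_m\supseteq\G_1$ then every matching is admissible for both $G_m$ and $\G_1$, and by Lemma \ref{window} it already extends in $\G_1$. All other values of $m$ are covered by Lemma \ref{window}. This proves Theorem \ref{th1}.\qed

\subsection{Proof of Corollaries \ref{cor1} and \ref{cor2}}
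If $\delta(G)\ge2$ then every perfect matching is admissible, and if $\delta(G)\ge3$ then every matching is. Conversely, a matching does not extend if $G$ has an isolated vertex, or if it pairs a vertex of degree one with its neighbor. If a vertex has exactly two neighbors, then the single edge joining them does not extend. This proves Corollary \ref{cor1}(a),(b).

When $\G_0\subseteq G\subseteq\G_1$, the forced edges form vertex disjoint stars inside $V_*$. A cycle violating (ii) must therefore use an edge of $M$, and both ends of this edge meet forced edges. So
\begin{equation}\label{inside}
\text{(ii) holds whenever no edge of $M$ lies inside $V_*$.}
\end{equation}
Given its size, $V_*$ is a uniformly random set. It contains an edge of a fixed matching with probability at most $o(1)+n(\log^6n/n)^2=o(1)$. This proves Corollary \ref{cor1}(c) for matchings. For a general $F$ with set of ends $U$, replace each nontrivial path by an edge joining its ends. The resulting matching extends in $G_m[U]$ if and only if $F$ extends in $G_m$. The edges inside $U$ arrive in uniformly random order and $|U|\to\infty$, so the case of matchings applies.

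For Corollary \ref{cor2}, let $\G_i$ consist instead of the white edges with label at most $2p_i$. The pair $(\G_0,\G_1)$ has the same distribution as before. Given this pair, each edge outside $\G_1$ is black with label at most $2p_1$ with probability $p_1/(1-p_1)$. So w.h.p.\ no such edge lies inside $V_*$. By \eqref{inside} and Lemma \ref{window}, up to label $2p_1$ every black perfect matching extends in the white graph, provided that the latter has no isolated vertex. After that the white graph contains $\G_1$, in which every matching extends. A black perfect matching extended by white edges is a zebraic Hamilton cycle.\qed

\section{Proof of Theorem \ref{th2}}\label{th2proof}
\subsection{Outline of proof}\label{outline2}
There are four phases.
\begin{description}
\item[(a)] We pass to a uniform spanning subdigraph of bounded degree and girth $\Omega(\log n)$.
\item[(b)] We cover a constant fraction of the vertices by \emph{switches}. These are cycles of length $O(\log n)$ whose arcs alternate in direction. Each has two perfect matchings, and we postpone the choice between them.
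\item[(c)] We build a \emph{router}, which can close up a family of paths with $O(n/\log^3n)$ prescribed ends into a single cycle. We cover everything else by directed paths of length $O(\log\log n)$ that start and finish at the switches or the router. Any choice of matchings now gives a cycle factor, but some of its cycles may miss the router.
\item[(d)] We choose the matchings at random. Because of the girth, following the cycle factor is then much like taking a random walk, which reaches the router long before it meets a switch for the second time. The Local Lemma shows that this can happen for all starting points at once.
\end{description}
Phase (a) uses the Local Lemma in the manner of Bilu and Linial \cite{BL} and of Benjamini, Fraczyk and Kun \cite{BFK}, who found spanning expanders of large girth. For embeddings we use the method of Friedman and Pippenger \cite{FPi} with the rollback step of \cite{DKN}; see \cite{CMM} for a colored form. The router is a directed version of the Hamilton routers of Bowtell, Montgomery, M\"uyesser and Pokrovskiy \cite{BMMP}; see also \cite{LA} and the sorting networks in \cite{HMMP,DMMPS}. We prove all of these tools in the form that we need. The main new ingredient is the use of switches in (b) and (d).

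\subsection{Phase 1: Removing short cycles}
\begin{lemma}\label{sample}
Let $\Delta$ be sufficiently large and let $D$ have all in-degrees and out-degrees at most $\Delta$. Let $0<q\le1$, and suppose that $a=q\Delta\ge\Delta^{1/20}$. Let $\cC$ be a family of cycles of the underlying multigraph such that, for each $j$, every vertex lies on at most $(100q)^{-j}$ members of length $j$. Then $D$ has a spanning subdigraph $H$ that contains no member of $\cC$ and satisfies, for all $v,S,T$,
\[
|d_H^\pm(v)-qd_D^\pm(v)|\le a^{2/3},\qquad|e_H(S,T)-qe_D(S,T)|\le a^{2/3}(|S|+|T|).
\]
\end{lemma}
\begin{proof}
Form the bipartite graph with an edge $u^+v^-$ for each arc $uv$ of $D$. Call $(S,T)$ \emph{connected} if $S^+\cup T^-$ induces a connected subgraph. By summing over components, it is enough to obtain the second inequality for connected pairs. Each vertex of $D$ lies in $S\cup T$ for at most $2(e\Delta)^j$ connected pairs with $|S|+|T|=j$.

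Keep each arc independently with probability $q$. We have three kinds of bad event, each with a \emph{support}. The first two bounds come from \eqref{ch1}.
\begin{itemize}
\item The first inequality fails at $v$. The support is $\set v$ and the probability is at most $4e^{-a^{1/3}/3}$.
\item The second fails for a connected pair with $|S|+|T|=j$. The support is $S\cup T$ and the probability is at most $2e^{-ja^{1/3}/3}$.
\item A member of $\cC$ of length $j$ is kept. The support is its vertex set and the probability is $q^j$.
\end{itemize}
Let $s(\cA)$ be the size of the support. The events whose support contains a given vertex have total weight at most
\[
4e^{1-a^{1/3}/3}+4\sum_{j\ge1}\left(e^2\Delta e^{-a^{1/3}/3}\right)^j+\sum_{j\ge2}\left(\frac e{100}\right)^j\le\frac14.
\]
Two events that share an arc have intersecting supports, unless they are events of the first kind at adjacent vertices. The events of the first kind at the neighbors of a vertex have total weight at most $8\Delta e^{1-a^{1/3}/3}\le1/4$. So \eqref{lll1} holds.
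\end{proof}

\begin{lemma}\label{girth}
Let $d_0$ be sufficiently large in terms of $K$ and let $\e\le d_0^{-11}$. Every $(d,K,\e)$-uniform digraph on $n$ vertices has a spanning $(d_0,3K,\frac12d_0^{-1/4})$-uniform subdigraph of girth greater than $\log n/(10\log d_0)$.
\end{lemma}
\begin{proof}
Let $d_1=d_0^{10}$. By \eqref{large} we have $d,n\ge d_1$. We first lower the degree parameter from $d$ to $d_1$. If its current value is $x>d_1$, put $x'=\max\{\sqrt x,d_1\}$ and apply Lemma \ref{sample} with $\Delta=2Kx$, $q=x'/x$ and $\cC=\emptyset$. The new parameter is $x'$. The normalized quantities
\[
\frac{d^\pm(v)}x\qquad\text{and}\qquad\frac{e(S,T)}{x(|S|+|T|)}
\]
change by at most $2K(x')^{-1/3}$. These changes sum to at most $6Kd_1^{-1/3}$ over all steps. So the bound $\Delta$ is valid throughout, and we finish with a $(d_1,2K,d_1^{-1/4})$-uniform digraph.

Let $\cC$ be the set of cycles of length at most $\ell=\log n/\log d_1$ in its underlying multigraph. Those through a vertex $v$ lie in the ball of radius $\ell/2$ around $v$. This ball has at most $2(4Kd_1)^{\ell/2}\le2n^{2/3}$ vertices. By \eqref{disc}, a subset $S$ of the ball spans at most
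\[
d_1|S|\left(2n^{-1/3}+2d_1^{-1/4}\right)\le3d_1^{3/4}|S|
\]
edges. So the ball can be ordered in such a way that each vertex sends at most $6d_1^{3/4}$ edges to earlier vertices. Its adjacency matrix is then $\mathbf R+\mathbf R^\top$, where $\mathbf R$ is nonnegative with row sums at most $6d_1^{3/4}$ and column sums at most $4Kd_1$. The square of the operator norm of $\mathbf R$ is at most the product of these bounds. Hence the adjacency matrix has norm at most $\rho=10\sqrt K\,d_1^{7/8}$, and $v$ lies on at most $\rho^j$ members of $\cC$ of length $j$.

Take $q=d_0/d_1=d_1^{-9/10}$, so that $\rho\le1/(100q)$. Apply Lemma \ref{sample} once more, with $\Delta=2Kd_1$ and this $\cC$. The normalized quantities change by at most $2Kd_0^{-1/3}$, and the lemma follows.
\end{proof}

By \eqref{large}, taking $\e$ small makes $n$ as large as we wish in terms of $d_0$. We now rename $d_0$ as $d$ and $3K$ as $K$, and use the parameters of Section \ref{notation}. It remains to find a Hamilton cycle under the following assumptions:
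\begin{quote}
$d$ is large in terms of $K$, and $n$ is large in terms of $d$. The digraph $D$, with vertex set $V$ of size $n$, is $(d,K,\eta/2)$-uniform and has girth greater than $g$.
\end{quote}

\subsection{Embedding switches and routers}\label{tools}
Any digraph on $V$ that satisfies \eqref{disc} with $\e=\eta$ has the following two properties.
\begin{description}
\item[(E1)] If $|S|,|T|\ge\mu$ then there is an arc from $S$ to $T$.
\item[(E2)] Let $\beta\ge\gamma$. If every vertex of $S$ has at least $\beta d$ out-neighbors in $T$, then
\[
|T|\ge\min\set{\frac{\beta n}3,\frac{\beta|S|}{3\eta}}.
\]
The same holds for in-neighbors.
\end{description}
Property (E1) holds because $d\mu^2/n>2\eta d\mu$. Property (E2) follows from $\beta|S|\le|S||T|/n+\eta|S|+\eta|T|$ and $\eta\le\beta/3$.

Fix a partition $V=V_1\cup V_2\cup A\cup B$ such that every vertex has at least $\alpha d$ in-neighbors and at least $\alpha d$ out-neighbors in each part. To see that one exists, assign the vertices to parts at random. By \eqref{ch1} the requirement fails at a given vertex with probability $e^{-\Omega(d/K^3)}$. This event shares variables with $O(K^2d^2)$ others, so \eqref{lll2} holds. By (E2) each part has at least $\alpha n/3$ vertices.

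To \emph{add an ear} to a digraph is to add a path of length between $k$ and $2k$, with its arcs oriented arbitrarily, whose interior vertices are new and whose ends are already present. The two ends may coincide.

\begin{lemma}\label{embed}
Let $i\in\set{1,2}$. Let $\Phi$ be a digraph with at most $\alpha n/20$ vertices and maximum total degree at most four, obtained from a set of isolated initial vertices by adding ears. Any injection of some of the initial vertices into $V\setminus V_i$ extends to an embedding of $\Phi$ in $D$ that maps all other vertices into $V_i$.
\end{lemma}
\begin{proof}
A \emph{slot} is a pair $z=(v,+)$ or $z=(v,-)$ with $v\in V$. Let $N(z)$ be the set of out-neighbors, respectively in-neighbors, of $v$ in $V_i$. For a set $S$ of slots let $N(S)=\bigcup_{z\in S}N(z)$. At least half of the slots in $S$ have the same sign, so (E2) gives
\begin{equation}\label{slots}
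|N(S)|\ge\min\set{\frac{\alpha n}3,\frac{\alpha|S|}{6\eta}}.
\end{equation}
We keep a set $\Omega\subseteq V_i$ of used vertices, initially empty and always of size at most $\alpha n/4$. Each slot has a budget $c(z)$, initially 10. We maintain the invariant
\[
f(S):=|N(S)\setminus\Omega|-\sum_{z\in S}c(z)\ge0\qquad\text{whenever }|S|\le2\mu.
\]
It holds at the start by \eqref{slots}. Call $S$ \emph{critical} if $|S|\le2\mu$ and $f(S)=0$. If $\mu<|S|\le2\mu$ then $f(S)\ge\alpha n/12-20\mu>0$. So critical sets have size at most $\mu$. As $f$ is submodular, it follows that the union of two critical sets is critical.

To \emph{grow} from a slot $z$ with $c(z)\ge1$, let $S^*$ be the union of all critical sets not containing $z$. Then
\[
0\le f(S^*\cup\set z)=|N(z)\setminus(N(S^*)\cup\Omega)|-c(z),
\]
so there is a vertex $w\in N(z)\setminus(N(S^*)\cup\Omega)$. Add $w$ to $\Omega$ and lower $c(z)$ by one. The value $f(S)$ drops, by one, only if $z\notin S$ and $w\in N(S)$. No such $S$ is critical, so the invariant is kept. At any later time we may \emph{undo} this step, by removing $w$ from $\Omega$ and raising $c(z)$ by one. Since $z\in S$ implies $w\in N(S)$, this lowers no value of $f$.

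Grow a path from a vertex of $A$, and use its new vertices as images for the initial vertices that have none. Now embed the ears in order. Let an ear have length $\ell$ and ends embedded at $u,v$. Put $r=\lceil\log_2\mu\rceil$, so that $\ell\ge2r+1$. From $u$ grow a complete binary tree of depth $r$. From $v$ grow a path of length $\ell-2r-1$, followed by a complete binary tree of depth $r$. At each depth use the direction that the ear requires. By (E1) there is an arc of the required direction between the two sets of leaves, and it completes a copy of the ear. Undo the steps that created the tree vertices not on this copy.

No slot is ever charged more than one unit for the initial path, four for completed ears and four for the current trees. Also $|\Omega|\le\alpha n/20+8\mu+2k\le\alpha n/4$ throughout.
\end{proof}

A \emph{switch} has \emph{inputs} $x_i$ and \emph{outputs} $y_i$, and arcs $x_iy_i$ and $x_iy_{i+1}$, for $i\in\mathbb Z_k$. Its underlying graph is a cycle of length $2k$, so it can be added as an ear. In \emph{state} $\sigma\in\set{0,1}$ the switch uses the arcs $x_iy_{i+\sigma}$.

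\begin{lemma}\label{router}
Let $P,Q$ be disjoint subsets of $V\setminus V_2$ with $|P|=|Q|=t$, where $2\le t\le n/\log^{5/2}n$. There is a set $W\subseteq V_2$ with the following property. If $V\setminus W$ can be partitioned into $t$ directed paths from $Q$ to $P$, then $D$ is Hamiltonian.
\end{lemma}
\begin{proof}
A \emph{comparator} is a switch together with a directed path of length $k$ from $y_i$ to $x_{i+1}$ for each $i\ne0,1$, these paths having new interior vertices. Write $\leadsto$ for these paths. Since $k$ is even, each state partitions the comparator into two directed paths:
\begin{align*}
\text{state 0:}\quad&x_1y_1\quad\text{and}\quad x_2y_2\leadsto x_3y_3\leadsto\cdots\leadsto x_0y_0;\\
\text{state 1:}\quad&x_1y_2\leadsto x_3y_4\leadsto\cdots\leadsto x_{k-1}y_0\quad\text{and}\quad x_2y_3\leadsto x_4y_5\leadsto\cdots\leadsto x_0y_1.
\end{align*}
So the two states join $\set{x_1,x_2}$ to $\set{y_0,y_1}$ in the two possible ways.

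Let $P=\set{u_1,\ldots,u_t}$ and $Q=\set{v_1,\ldots,v_t}$. Take $t-1$ comparators, marking the vertices of the $j$th with a superscript $j$. Add directed paths of length $k$, called \emph{wires}, as follows:
\[
u_1\leadsto x_1^1,\qquad y_1^j\leadsto x_1^{j+1}\ \ (j\le t-2),\qquad y_1^{t-1}\leadsto v_t,
\]
\[
u_{j+1}\leadsto x_2^j\quad\text{and}\quad y_0^j\leadsto v_j\qquad(j\le t-1).
\]
This digraph is the \emph{router}. It has $O(tk^2)=o(n)$ vertices and is built by adding ears to $P\cup Q$ and one vertex of each comparator. Embed it by Lemma \ref{embed} with $i=2$, and let $W$ be the set of its vertices outside $P\cup Q$.

Given the $t$ paths, every choice of states gives a partition of $V$ into directed cycles. Choose states that minimize the number of cycles. The two paths of each comparator then lie on the same cycle, since otherwise changing its state would merge two cycles. Consecutive comparators are joined by a wire, so all comparators lie on one cycle. Every cycle meets a comparator, and so there is only one cycle.
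\end{proof}

\subsection{Phase 2: Laying down chains of switches}
Call $x_1$ the \emph{entry} of a switch and $y_0$ its \emph{exit}. Note that there is no arc from the entry to the exit. A \emph{chain} is a sequence of $k^2$ switches in which the exit of each switch is identified with the entry of the next. The identified vertices are \emph{junctions}. A chain is connected and has at most $2k^3$ vertices.

By Lemma \ref{embed} we can embed $\lceil2\gamma n/(k^2(k-1))\rceil$ disjoint chains in $V_1$, as they have at most $5\gamma n=\alpha n/20$ vertices in total. From now on ``switch'' refers only to these switches. Let
\begin{align*}
X&=\set{\text{inputs that are not entries}},&Q_0&=\set{\text{entries of the first switches of chains}},\\
Y&=\set{\text{outputs that are not exits}},&P_0&=\set{\text{exits of the last switches of chains}}.
\end{align*}
Then $|X|=|Y|\ge2\gamma n$ and $|P_0|=|Q_0|=O(n/\log^3n)$.

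We next remove the arcs that could lead quickly back to a switch. For $y\in Y$ let $Z_y$ be the union of the switch containing $y$ and the preceding switch in its chain, if there is one. An arc leaving $y$ is \emph{forbidden} if it is the first arc of a directed path in $D$ of length at most $g/4$ from $y$ to $Z_y-y$.

\begin{lemma}\label{forbid}
At most $\eta d/2$ forbidden arcs leave each $y\in Y$.
\end{lemma}
\begin{proof}
The vertices of $Z_y-y$ can be covered by $O(k/g)=O(\log d)$ paths of length at most $g/4$ in its underlying graph, where the implied constant is absolute. Suppose that two directed paths as in the definition have different first arcs and end on the same covering path. Then there is a cycle through $y$ of length at most $3g/4$, which is impossible. So there are $O(\log d)$ forbidden arcs at $y$, and this is less than $\eta d/2=d^{3/4}/2$.
\end{proof}

Let $D'$ be obtained from $D$ by deleting all forbidden arcs. It satisfies \eqref{disc} with $\e=\eta$, and hence (E1) and (E2). In $D'$ every vertex still has at least $\alpha d/2$ in-neighbors in $A$ and at least $\alpha d/2$ out-neighbors in $B$.

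\subsection{Phase 3: Covering the remaining vertices}
In this phase, neighbors are taken in $D'$. We first sort $A$ according to how quickly its vertices can be reached from $Y$. Let $R_0=A$. For $j\ge1$ let
\[
A_j=\set{v\in R_{j-1}:v\text{ has at least $\gamma d$ in-neighbors in }Y\cup(A\setminus R_{j-1})},\qquad R_j=R_{j-1}\setminus A_j.
\]
We claim that
\begin{equation}\label{decay}
|R_j|\le e^{-j}n.
\end{equation}
By \eqref{disc} we have $\gamma d|R_1|\ge e_{D'}(Y,R_1)\ge2\gamma d|R_1|-\eta dn$, so that $|R_1|\le\eta n/\gamma<\gamma n/3$. For $j\ge1$, each vertex of $R_{j+1}$ has at least $(\alpha/2-\gamma)d\ge\gamma d$ in-neighbors in $R_j$. Since $|R_j|<\gamma n/3$, (E2) gives $|R_j|\ge\gamma|R_{j+1}|/(3\eta)\ge e|R_{j+1}|$. This proves \eqref{decay}.

Define $B_j$ and $R_j'$ in the same way, with $B$, $X$ and out-neighbors in place of $A$, $Y$ and in-neighbors. The same argument gives $|R_j'|\le e^{-j}n$. So we can choose sets
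\[
R_J\subseteq Q_1\subseteq A,\qquad R_J'\subseteq P_1\subseteq B,\qquad|P_1|=|Q_1|=\lfloor n/\log^3n\rfloor.
\]
Apply Lemma \ref{router} to $P=P_0\cup P_1$ and $Q=Q_0\cup Q_1$ to obtain $W\subseteq V_2$. Let $I$ be the set of vertices that lie neither in a chain nor in $W\cup P_1\cup Q_1$.

\begin{lemma}\label{links}
The set $Y\cup Q_1\cup I\cup X\cup P_1$ can be partitioned into directed paths of $D'$ from $Y\cup Q_1$ to $X\cup P_1$, each having its interior in $I$ and length at most $7\log\log n$.
\end{lemma}
\begin{proof}
The sets
\[
A_1\cap I,\ \ldots,\ A_J\cap I,\quad(V_1\cup V_2)\cap I,\quad B_J\cap I,\ \ldots,\ B_1\cap I
\]
partition $I$. Keeping this order, cut them into at most $2J+1+n/\mu$ \emph{blocks} of size at most $\mu$. Add $Y\cup Q_1$ as an initial block and $X\cup P_1$ as a final block. Call an arc of $D'$ \emph{forward} if it goes from one block to a later one.

Consider the bipartite graph of forward arcs between copies of $I^+=Y\cup Q_1\cup I$ and $I^-=I\cup X\cup P_1$. The two sides have the same size $n'\ge|I|+2\gamma n$. A perfect matching gives the required paths, since forward arcs form no directed cycle and a path meets each block at most once.

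Each vertex of $I^-$ receives at least $\gamma d$ forward arcs. For a vertex of $A_j$ this follows from the definition of $A_j$, and every other vertex of $I^-$ comes after all of $A$. In the same way, each vertex of $I^+$ sends at least $\gamma d$ forward arcs.

Suppose that there is no perfect matching. By Hall's theorem there are $S\subseteq I^+$ and $T\subseteq I^-$ with $|S|+|T|>n'$ and no forward arc from $S$ to $T$. The forward arcs from $S$ all end in $I^-\setminus T$, which is smaller than $S$. So (E2) gives $|S|>\gamma n/3\ge\mu$, and similarly $|T|\ge\mu$.

Take the first block which, together with the earlier ones, contains at least $\mu$ vertices of $S$. By (E1), fewer than $\mu$ vertices of $T$ come after it. Hence it is not the initial block. It is not the final block either, since that is disjoint from $S$. So it lies in $I$ and has size at most $\mu$. Apart from fewer than $2\mu$ exceptions, the vertices of $S$ lie in this or later blocks of $I$, and those of $T$ lie in this or earlier blocks of $I$. Therefore $|S|+|T|\le|I|+3\mu<n'$, a contradiction.
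\end{proof}

We call these paths \emph{links}. Choose a state for each switch, and take the arcs that the switches use together with the links. Every vertex of $V\setminus W$ then has in-degree and out-degree one, except that the vertices of $Q$ have in-degree zero and those of $P$ have out-degree zero. Thus $V\setminus W$ is partitioned into directed paths from $Q$ to $P$ and directed cycles. By Lemma \ref{router}, it only remains to find states for which there are no cycles.

\subsection{Phase 4: Setting the switches}
Each input $x$ is an input of exactly one switch, which we denote by $Z(x)$. For an output $y$, let $\pi(y)$ be the next input after $y$. That is, $\pi(y)=y$ if $y$ is a junction, and $\pi(y)=x$ if $y\in Y$ and its link ends at $x\in X$. In the other cases $y$ leads to $P$ and $\pi(y)$ is undefined. The map $\pi$ is injective.

There is a \emph{step} from $x$ to $\pi(y)$ whenever $xy$ is an arc of $Z(x)$ and $\pi(y)$ is defined. At most two steps leave any input, and at most two enter it. A \emph{route} of length $t$ is a sequence of inputs $u_0,u_1,\ldots,u_t$ with a step from each to the next. Our first lemma says that short routes spread out and do not return.

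\begin{lemma}\label{short}
\leavevmode
\begin{description}
\item[(a)] There is at most one route of length $h$ with given first and last vertices.
\item[(b)] If $u_0,\ldots,u_t$ is a route and $1\le t\le2h$, then $Z(u_t)\ne Z(u_0)$.
\end{description}
\end{lemma}
\begin{proof}
A route of length at most $2h$ traces a directed walk in $D$ of length at most $2h(1+7\log\log n)\le g/4$. By the girth condition this walk is a path. Two different routes as in (a) would trace different paths with the same ends, and give a cycle of length at most $g/2$. This proves (a).

Suppose that $Z(u_t)=Z(u_0)=Z$, and let $y$ be the output used by the first step. If $y\in Y$, then the first arc of its link begins a directed path of length at most $g/4$ to $u_t\in Z$. This arc is forbidden, but links contain no forbidden arcs. Otherwise $y=u_1$ is the entry of the switch after $Z$, and so $t\ge2$. The second step uses an output $y'$ of that switch which is not its exit. Then $y'\in Y$ and $Z\subseteq Z_{y'}$, so the first arc of the link from $y'$ is forbidden. This is again a contradiction.
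\end{proof}

The second lemma says that long routes are rare. It uses the fact that every chain is connected and contains a vertex of $P$.

\begin{lemma}\label{long}
There are at most $2^L/n$ routes of length $L$.
\end{lemma}
\begin{proof}
Let $\bT$ be the matrix, indexed by inputs, with entry $1/2$ for each step and zeros elsewhere. Its row and column sums are at most one, so its operator norm is at most one. We must show that $\one^\top\bT^L\one\le1/n$.

Let $f$ be a real vector indexed by inputs. Define $\hat f$ on the vertices of the chains by $\hat f(x)=f(x)$ for inputs and $\hat f(y)=f(\pi(y))$ for outputs, with $\hat f(y)=0$ if $\pi(y)$ is undefined. The two definitions agree at junctions. Summing over all arcs $xy$ of all switches, and using the injectivity of $\pi$, we get
\begin{equation}\label{energy}
\sum_{xy}(\hat f(x)-\hat f(y))^2=2\|f\|^2+2\sum_{\text{outputs }y}\hat f(y)^2-4\langle f,\bT f\rangle\le4\langle f,(\bI-\bT)f\rangle.
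\end{equation}
Each input $x$ is joined within its chain, by a path of length at most $2k^3$, to a vertex of $P_0$, where $\hat f$ vanishes. By Cauchy--Schwarz, $f(x)^2$ is at most $2k^3$ times the contribution of that chain to the left side of \eqref{energy}. A chain has at most $2k^3$ inputs, so summing over $x$ gives
\[
\|f\|^2\le16k^6\langle f,(\bI-\bT)f\rangle.
\]
It follows that
\[
\left\|\frac{f+\bT f}2\right\|^2\le\|f\|^2-\frac12\langle f,(\bI-\bT)f\rangle\le\left(1-\frac1{32k^6}\right)\|f\|^2.
\]
The numbers $\one^\top\bT^j\one$ do not increase with $j$. So by the binomial theorem
\[
\one^\top\bT^L\one\le\one^\top\left(\frac{\bI+\bT}2\right)^L\one\le n\exp\set{-\frac L{64k^6}}=ne^{-k^2/64}\le\frac1n.\qedhere
\]
\end{proof}

\begin{lemma}\label{states}
There is a choice of states for which the links and the arcs used by the switches contain no directed cycle.
\end{lemma}
\begin{proof}
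Choose the states uniformly and independently. A route is \emph{followed} if all of its switch arcs are used. Call a route $u_0,\ldots,u_t$ with $1\le t\le L$ \emph{bad} if the switches $Z(u_0),\ldots,Z(u_{t-1})$ are distinct and either $t=L$ or $Z(u_t)=Z(u_0)$. In the latter case we say that it \emph{returns}. The event that a bad route of length $t$ is followed depends on $t$ switches and has probability $2^{-t}$.

Suppose that there is a directed cycle. It contains a switch arc, and going round it repeatedly gives an infinite route $u_0,u_1,\ldots$ that is followed. Let $j$ be least such that $Z(u_j)=Z(u_i)$ for some $i<j$. If $j\le L$ then $u_i,\ldots,u_j$ is bad, and otherwise $u_0,\ldots,u_L$ is bad. So it is enough to find states for which no bad route is followed.

Fix an input $x$ and integers $0\le i<t\le L$. We claim that
\begin{equation}\label{count}
\text{at most $k2^{t-h}$ returning bad routes of length $t$ have $u_i=x$.}
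\end{equation}
By Lemma \ref{short}(b) we may assume that $t>2h$. If $i\le t-h$, then working backwards and forwards from $u_i$ we have at most $2^{t-h}$ choices for $u_0,\ldots,u_{t-h}$. There are then $k$ choices for $u_t$, which is an input of $Z(u_0)$, and Lemma \ref{short}(a) determines the rest. If $i>t-h$ then $i>h$, and we choose $u_h,\ldots,u_t$ first and $u_0$ afterwards. This proves \eqref{count}.

Now fix a switch, and sum \eqref{count} over its $k$ inputs and over $i$ and $t$. Together with Lemma \ref{long}, this shows that the bad events depending on this switch have total probability at most $k^2L^22^{-h}+1/n$. Each bad event $\cA$ depends on at most $L$ switches. Hence
\[
\sum_{\cB\sim\cA}\Pr(\cB)\le k^2L^32^{-h}+\frac Ln=o(1),
\]
because $k$ and $L$ are polylogarithmic while $h\ge\sqrt{\log n}$. So \eqref{lll2} holds.
\end{proof}

Lemmas \ref{router} and \ref{states} give a Hamilton cycle in $D$. This proves Theorem \ref{th2}.\qed

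\section{Proof of Theorem \ref{th3}}\label{th3proof}
Let $\e$ be small in terms of $K$. By \eqref{large}, both $d$ and $n$ are then large. From
\[
\frac{d|U|}K\le e(U,U)\le\frac{d|U|^2}n+2\e d|U|
\]
we get $|U|\ge n/(2K)$. So the number $n'$ of paths of $F$, counting isolated vertices, is at least $n/(4K)$. Put $d'=dn'/n$, so that $d/(4K)\le d'\le d$.

Orient the paths independently at random. Each then has a \emph{start} and a \emph{finish}, which coincide for an isolated vertex. For $v\in U$, the number of starts adjacent to $v$ in $G$ is a sum of independent indicators, one for each path, with mean between $d/(2K)$ and $Kd$. By \eqref{ch1} it is less than $d/(4K)$ with probability at most $2e^{-d/(48K^3)}$. The same is true for finishes. Each of these events shares variables with $O(K^2d^2)$ others, so \eqref{lll2} holds. Fix an orientation for which none of them occurs.

Let $D$ be the digraph whose vertices are the paths of $F$, with an arc from one path to another whenever the finish of the first is adjacent in $G$ to the start of the second. Its in-degrees and out-degrees lie between $d/(4K)-1\ge d'/(5K)$ and $Kd\le4K^2d'$. For sets $S,T$ of paths, apply \eqref{disc} to the finishes of $S$ and the starts of $T$. At most $|S|$ of the pairs counted there correspond to loops, which $D$ omits. Since $1\le4\e d$ by \eqref{large},
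\[
\left|e_D(S,T)-\frac{d'|S||T|}{n'}\right|\le5\e d(|S|+|T|)\le20K\e d'(|S|+|T|).
\]
So $D$ is $(d',5K^2,20K\e)$-uniform. For small enough $\e$ it has a directed Hamilton cycle, by Theorem \ref{th2}. Replacing each vertex of this cycle by its path gives a Hamilton cycle of $G\cup F$ that contains $F$.\qed

\end{document}
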